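# The ground state energy of a low density Bose gas: a third order upper bound for all radial repulsive potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let bosons in three dimensions interact through a radial potential $V$ with values in $[0,\infty]$ and finite scattering length $a$. Hard cores and arbitrary integrable tails are allowed. We prove that at small density $\varrho$ the ground state energy per particle in the thermodynamic limit satisfies
$$
e(\varrho)\le 4\pi a\varrho\Big[1+\frac{128}{15\sqrt\pi}(\varrho a^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\varrho a^3\log(\varrho a^3)+C\varrho a^3\Big],
$$
with $C$ independent of $V$. The logarithmic term is the one predicted by Wu, Hugenholtz–Pines and Sawada. As an upper bound it was previously known only for square integrable potentials of compact support, which excludes hard spheres.

## 1. Introduction

The ground state energy per particle of a dilute Bose gas with short range interaction is expected to be
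$$
e(\varrho)=4\pi a\varrho\Big[1+\frac{128}{15\sqrt\pi}(\varrho a^3)^{1/2}+8\Big(\frac{4\pi}{3}-\sqrt3\Big)\varrho a^3\log(\varrho a^3)+O(\varrho a^3)\Big].\tag{1}
$$
The second term is due to Lee, Huang and Yang [LHY], and the third to Wu [W], Hugenholtz–Pines [HP] and Sawada [S].

The first term was proved by Dyson [D] and Lieb–Yngvason [LY]. For smooth potentials with a small coupling constant $\lambda$, Erdős, Schlein and Yau [ESY] obtained the second term as an upper bound, up to a factor $1+O(\lambda)$. Yau and Yin [YY] removed this factor (see also [BCS]), and Fournais and Solovej [FS] proved the matching lower bound.

Two lines of work give the best upper bounds so far. Brooks, Oldenburg, Saint Aubin and Schlein [BOSS] proved (1) as an upper bound for compactly supported radial $V\in L^2$, with an error constant depending on $V$. The Gross–Pitaevskii analogue had been obtained in [COSS]. Basti, Brooks, Cenatiempo, Olgiati and Schlein reached the second term for hard spheres [B1], and then for all repulsive potentials of compact support [B2]. Their relative error is $(\varrho a^3)^{1/2+\delta}$ for some small $\delta>0$.

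Here we prove (1) as an upper bound for every radial repulsive potential with finite scattering length, hard spheres included, and with an absolute error constant. We prove no lower bound. We also do not treat the attractive parts allowed in [BOSS] or the non-radial potentials allowed in [B2].

Our trial state is a Jastrow function [J] with triplet correlations [F] and the phonon tail of Reatto and Chester [RC]. The triplet factor comes from Tan's expansion of the three-body wave function [T]. We write the kinetic energy in the Jackson–Feenberg form [F], so that only two- and three-point correlation functions are needed.

The difficulty is that $|\Psi|^2$ describes a classical gas with long range interaction, outside the usual convergence regime of the cluster expansion. We truncate the long range interaction in a convex way. The truncated gas then satisfies a Poincaré inequality uniformly in the volume. This inequality shows that the truncation is almost never active, and it determines the correlation functions to the required precision. Its proof uses the coercivity identity for birth and death processes [KL, BCDP] and the observation of Kondratiev, Kuna and Ohlerich [KKO] that positive definite kernels enter this identity with a favourable sign. We also use a cutoff on the local particle number, a device used in a different form in [BOSS].

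## 2. Setup

Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial, integrable outside some ball, and not almost everywhere zero. Let $\Lambda=[-L/2,L/2]^3$ be the torus and $V_L$ the periodization of $V$. Denote by $E(N,L)$ the infimum of the quadratic form of
$$
H_N=-\sum_i\Delta_i+\sum_{i<j}V_L(x_i-x_j)
$$
over normalized symmetric functions. We set $e(\varrho)=\limsup E(N,L)/N$ as $L\to\infty$ and $N/L^3\to\varrho$.

The scattering length $a\in(0,\infty)$ is defined by
$$
4\pi a=\min\Big\{\int|\nabla f|^2+\tfrac12Vf^2:\ 1-f\in\dot H^1(\mathbb R^3)\Big\}.
$$
The minimizer $f_0$ is unique and radial, and $0\le f_0\le1$. Put
$$
w=1-f_0,\qquad g=\Delta f_0,\qquad \nu=|\nabla f_0|^2+\tfrac12Vf_0^2 .
$$
For test functions $\chi\ge0$, the variations $(f_0-t\chi)_+$ show that $g$ is a positive measure, and the variations $f_0(1\pm t\chi)$ show that $\Delta f_0^2=2\nu$. The theorems of Gauss and Newton then give, for almost every $r$,
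$$
\int_{|x|\le r}\nu=f_0(r)\,g(\{|x|\le r\}),\qquad g(\mathbb R^3)=4\pi a,\qquad w(x)=\int\frac{dg(y)}{4\pi\max(|x|,|y|)}.\tag{2}
$$
We measure the range of the interaction by
$$
\ell=a+\frac1{4\pi a}\int\min(|x|,\xi)\,dg(x),\qquad \xi=(\varrho a)^{-1/2}.\tag{3}
$$
If $V$ has range $R_0$, then $\ell\le a+R_0$. For every $V$, dominated convergence gives $\ell/\xi\to0$ as $\varrho\to0$.

Except in Theorem 1 and the comments after it, we scale lengths so that $a=1$. We write
$$
\varepsilon=\sqrt\varrho=1/\xi,\qquad \langle x\rangle=1+|x|,\qquad \operatorname{Lg}(x)=\log_+(\xi/\langle x\rangle).
$$
The construction contains a small absolute constant $\delta$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $\delta$, but not on $V,\varrho,L$. Constants called $C_0$ do not depend on $\delta$ either. After fixing $\delta$ we assume that $\varepsilon\ell$, and hence $\varepsilon$, is small. The side $L$ is taken large last.

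A finite configuration $X\subset\Lambda$ is identified with its counting measure, and $\mathcal N$ is its number of points. We write $X\pm x$ for adding or removing a point, and
$$
D_xF(X)=F(X+x)-F(X),\qquad (X-\varrho)(\chi)=\sum_{x\in X}\chi(x)-\varrho\int\chi .
$$
The kernel of $e^{t\Delta}$ is $p_t$. Finally, $\theta$ is a fixed smooth nonincreasing function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

## 3. The trial state

**Pair correlations.** Let $\mu=\varepsilon^{4/3}$ and $t_0=\delta^2\xi^2$. Define
$$
\omega(t)=16\int_0^1\sqrt{\frac{1-s}{s}}\,e^{-(\mu^2+16\pi\varrho s)t}\,ds,\qquad
\varphi_<=\int_0^{t_0}\omega\,p_t\,dt,\qquad \varphi_>=\int_{t_0}^\infty\omega\,p_t\,dt .
$$
Then $\omega$ decreases from $\omega(0)=8\pi$ to $0$, and $|\omega'|\lesssim\varrho$. The function $\varphi=\varphi_<+\varphi_>$ satisfies
$$
1+\varrho\hat\varphi(k)=\Big(1+\frac{16\pi\varrho}{k^2+\mu^2}\Big)^{1/2}.\tag{4}
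$$
In particular, $\tau:=1/\!\int\varphi$ is of order $\varrho\varepsilon^{1/3}$. Put
$$
u=\frac{\varphi_<*g}{8\pi},\qquad b=w-u,\qquad f_1=\frac{f_0}{1-b},\qquad f=f_1e^{-\varphi_>/2},\qquad m=1-f^2.\tag{5}
$$
On the torus we periodize $p_t$ and $\varphi_>$, replace $1-f_1^2$ by $\theta(2|x|/L)(1-f_1^2)$, and define $f$ and $m$ by the same formulas.

**Triplet correlations.** For three points and $\{i,j,k\}=\{1,2,3\}$, let
$$
r_i=|x_j-x_k|,\qquad y_i=\Big|x_i-\frac{x_j+x_k}2\Big|,\qquad r=\min_i r_i,\qquad R^2=\sum_i r_i^2 .
$$
Define
$$
P=\sum_{i<j}\frac1{r_ir_j},\qquad Q=\sum_i\frac{4}{\pi r_iy_i}\arctan\frac{2y_i}{\sqrt3\,r_i}.\tag{6}
$$
The function $Q$ is the term of order $a^2$ in the expansion of [T]. Let $s$ run over the scales $2^j/\delta\le\delta\xi$, $j\ge0$, and set
$$
h_s=\big(\theta(R/s)-\theta(2R/s)\big)(Q-P),\qquad h=\sum_sh_s .
$$
Thus $h=Q-P$ for $1/\delta\le R\le\delta\xi/4$, and $h=0$ unless $1\le R\le\delta\xi$. Put
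$$
T(X)=\sum_{i<j<k}h(x_i,x_j,x_k)-\varrho\sum_{i<j}\int h(x_i,x_j,x)\,dx .
$$
Our state is a truncated version of $e^{T}\prod_{i<j}f(x_i-x_j)$.

**Truncations.** Let $\Phi$ be the even convex function with $\Phi(0)=0$ and $\Phi''(y)=\theta(|y|/\tau)$. Set
$$
U_2(X)=\int_{t_0}^\infty dt\,\omega(t)\int_\Lambda\Phi(Y_t(y))\,dy,\qquad Y_t(y)=(X-\varrho)\big(p_{t/2}(y-\cdot)\big).
$$
Replacing $\Phi(y)$ by $y^2/2$ gives a functional $U_2^0$, which equals $\sum_{i<j}\varphi_>(x_i-x_j)$ plus a function of $\mathcal N$.

Let $\chi_s$ be the probability density proportional to $\theta(|x|/s)$. With distinct indices in all sums, put
$$
T_{s,y}=\sum_i\chi_s(x_i-y)\Big[\frac16\sum_{j,k}h_s(x_i,x_j,x_k)-\frac\varrho2\sum_j\int h_s(x_i,x_j,x)\,dx\Big],
$$
so that $T=\sum_s\int T_{s,y}\,dy$. Define
$$
\tilde T=\sum_s\int_\Lambda\theta\Big(\frac{N_{s,y}}{n_s}\Big)T_{s,y}\,dy,\qquad N_{s,y}=\sum_i\theta\Big(\frac{|x_i-y|}{4s}\Big),\qquad n_s=\sqrt s+\frac{\varrho s^3}\delta .
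$$

The trial state is the Fock space vector with components $\Psi(x_1,\dots,x_n)/\sqrt{n!}$, where
$$
\Psi(X)=z^{\mathcal N/2}\,e^{-U(X)/2}\prod_{i<j}f_1(x_i-x_j),\qquad U=U_2-2\tilde T.\tag{7}
$$
We will choose $z$ so that the expected density is exactly $\varrho$. This state gives the following bound.

**Theorem 1.** *There are absolute constants $c,C>0$ with the following property. If $V$ is as in Section 2 and $\ell<c\,\xi$, then*
$$
e(\varrho)\le4\pi a\varrho\Big[1+\frac{128}{15\sqrt\pi}(\varrho a^3)^{1/2}+8\Big(\frac{4\pi}3-\sqrt3\Big)\varrho a^3\log(\varrho a^3)+\Big(C-c\,\frac\ell a\Big)\varrho a^3\Big].\tag{8}
$$
*For each fixed $V$, the condition $\ell<c\,\xi$ holds for all sufficiently small $\varrho$.*

For hard spheres, $\ell=2a$. The theorem also covers every potential of [ESY], at any coupling strength.

The negative term in (8) matters for slow decay. If $V(x)\ge\text{const}\,|x|^{-3-\alpha}$ at infinity with $0<\alpha<1$, then $\ell$ grows at least like $\xi^{1-\alpha}$. In that case (8) shows that the energy lies below (1) by much more than the logarithmic term.

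## 4. Computation of the energy

Define
$$
W=|\nabla f|^2+\tfrac12Vf^2-\tfrac14\Delta f^2,\qquad \beta=\frac53-\frac{2\sqrt3}{\pi},
$$
with $V_L$ in place of $V$ on the torus. The many-body argument uses only the following properties of $f$ and $h$, which are proved in Section 5.

**Lemma 2.** *Statements (i) and (ii) hold on $\mathbb R^3$ and on all sufficiently large tori.*

*(i) We have $0\le f_1\le1$, $\int(1-f_1^2)\le16\pi\delta^2\xi^2$, $0\le\varphi_>\lesssim(\xi+|x|)^{-1}$ and $\|W\|_1\lesssim1$. Moreover,*
$$
0\le m\lesssim\langle x\rangle^{-1},\qquad\|m\|_2^2\lesssim\xi,\qquad m=\frac2{\langle x\rangle}+O\big(\varepsilon+\sqrt\ell\,\langle x\rangle^{-3/2}\big).\tag{9}
$$

*(ii) The operator $1+\varrho\,m*$ is inverted by convolution with a signed measure $S$ of total variation at most $4$. We put $\kappa=S*m$ and $K_0=\varrho\,\kappa*m$.*

*(iii) As $L\to\infty$, the torus version of $W$ converges in $L^1$ to its version on $\mathbb R^3$. The torus version of $K_0$ converges pointwise and boundedly.*

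*(iv) The function $h$ is Lipschitz and in $W^{2,1}_{\rm loc}$, with $|h_s|\le C_0s^{-2}$, $|\nabla h_s|\le C_0s^{-3}$ and $|\Delta h|\lesssim r^{-1}R^{-3}$. Here $\Delta$ acts on all three points. For $r_1\le y_1$,*
$$
Q-P=\beta y_1^{-2}+O(r_1y_1^{-3}).\tag{10}
$$

The aim of this section is the next lemma.

**Lemma 3.** *For a suitable $z$, the state (7) has expected density $\varrho$ and $\operatorname{Var}\mathcal N\lesssim\varrho|\Lambda|$. Its energy per volume $\mathcal E_L$ satisfies*
$$
\limsup_{L\to\infty}\mathcal E_L\le E_2+E_3+O(\varrho^3\sqrt\ell),
$$
*where*
$$
E_2=\varrho^2\int_{\mathbb R^3}\big(1+K_0-32\pi\beta\varrho\operatorname{Lg}\big)W,\qquad E_3=-\frac{\varrho^3}6\int_{\mathbb R^6}(h+2P)\,\Delta h .
$$
*Integrals over $\mathbb R^6$ are taken with one of the three points fixed.*

### The classical gas

Let $\mathbb E$ be the expectation for the probability measure proportional to $\Psi^2\,dx_1\cdots dx_n/n!$, and write $\|F\|_{(p)}=(\mathbb E|F|^p)^{1/p}$. This measure is translation invariant. We have $\Psi(X+x)^2=\lambda(x;X)\Psi(X)^2$, where
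$$
\lambda(x)=\lambda(x;X)=z\,e^{-D_xU}\prod_{y\in X}f_1(x-y)^2 .
$$
Relabelling variables gives the Georgii–Nguyen–Zessin identity [NZ]:
$$
\mathbb E\sum_{x\in X}F(x,X-x)=\mathbb E\int\lambda(x)F(x,X)\,dx.\tag{11}
$$

Since $|\Phi'|\le\tau$ and $0\le\Phi''\le1$, we have $|D_xU_2|\le1$ and $0\le D_xD_yU_2\le\varphi_>(x-y)$. For $k=1,2,3$ we also have
$$
|D_{x_1}\cdots D_{x_k}\tilde T|\le C_0\sum_s s^{-2}n_s^{3-k}\,\mathbf 1\big(\operatorname{diam}\{x_1,\dots,x_k\}\le8s\big).\tag{12}
$$
Indeed, the term with indices $s,y$ contributes only if $N_{s,y}(X)<n_s$ and all the $x_i$ are within $4s$ of $y$. In that case the differences of order $j$ of $T_{s,y}$ and of the cutoff are bounded by $C_0s^{-5}n_s^{3-j}$ and $C_0n_s^{-j}$. The discrete product rule and integration over $y$ give (12).

As $\sum_ss^{-2}n_s^2\le C_0\delta$, we get $|D_xU|\le2$ for small $\delta$. The density $\varrho(z)=\mathbb E\lambda(x)$ is continuous in $z$, and
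$$
e^{-2}z\big(1-16\pi\delta^2\xi^2\varrho(z)\big)\le\varrho(z)\le e^2z .
$$
Hence $\varrho(z)=\varrho$ for some $z\le2e^2\varrho$, which we fix. By (11), the correlation functions $\varrho_n$ then satisfy
$$
\lambda(x)\le110\varrho,\qquad \varrho_n(x_1,\dots,x_n)=\mathbb E\big[\lambda(x_1;X)\lambda(x_2;X+x_1)\cdots\big]\le(110\varrho)^n.\tag{13}
$$

**Lemma 4.** *If $|F|$ is bounded by a polynomial in $\mathcal N$, then*
$$
\operatorname{Var}F\le2\,\mathbb E\int\lambda(x)(D_xF)^2dx\le220\,\varrho\int\|D_xF\|_{(2)}^2\,dx .
$$

**Proof.** Consider the operator
$$
\mathcal AF=\sum_{x\in X}D_xF(X-x)-\int\lambda(x)D_xF\,dx .
$$
By (11), its quadratic form is $\mathcal D(F)=\mathbb E\int\lambda(x)(D_xF)^2dx$. We can write $\mathcal A=\mathcal N+\int\lambda-\mathcal B-\mathcal B^*$, where $\mathcal BF=\sum_{x\in X}F(X-x)$. By (11), $\mathcal B$ maps the $n$-particle sector to the next with norm at most $(110\varrho|\Lambda|(n+1))^{1/2}$. By the Kato–Rellich theorem, $\mathcal A$ is self-adjoint on the domain of $\mathcal N$, and bounded functions supported in finitely many sectors form a core. If $\mathcal D(F)=0$, removing points one at a time gives $F=F(\emptyset)$ almost surely. So the kernel of $\mathcal A$ consists of the constants.

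For $F$ in the core, expand $(\mathcal AF)^2$, apply (11) to every sum, and use $D_xF(X+y)=D_xF+D_xD_yF$. This gives the coercivity identity
$$
\mathbb E(\mathcal AF)^2=\mathcal D(F)+\mathbb E\iint\lambda(x)\lambda(y;X+x)(D_xD_yF)^2+\mathbb E\iint\lambda(x)\lambda(y)\,k(x,y)\,D_xF\,D_yF,
$$
where $k(x,y)=1-f_1(x-y)^2e^{-D_xD_yU}$.

We compare $k$ with
$$
k_+(x,y)=\int_{t_0}^\infty dt\,\omega(t)\int\Phi''(Y_t(y'))\,p_{t/2}(x-y')\,p_{t/2}(y-y')\,dy',
$$
which is positive semidefinite for every $X$. Since $\|p_{t/2}\|_\infty\lesssim\varrho\varepsilon$ for $t\ge t_0$ and $|\Phi'''|\lesssim1/\tau$, we have $|D_xD_yU_2-k_+|\lesssim\varepsilon^{2/3}\varphi_>$. Using also (12) and $\varphi_>^2\lesssim\varepsilon\varphi_>$, we find $|k-k_+|\le\bar k(x-y)$ with
$$
\bar k=C_0(1-f_1^2)+C_0\sum_ss^{-2}n_s\mathbf 1_{|x|\le8s}+O(\varepsilon^{2/3})\,\varphi_> .
$$
Now $\varrho\int\bar k\le C_0\delta^2+O(\varepsilon^{1/3})\le1/220$. By (13) and the Schur test, the last term in the coercivity identity is at least $-\frac12\mathcal D(F)$. Thus $\mathcal A^2\ge\frac12\mathcal A$, and the spectrum of $\mathcal A$ lies in $\{0\}\cup[\frac12,\infty)$. $\square$

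In particular, $\operatorname{Var}\mathcal N\lesssim\varrho|\Lambda|$. We next show that the truncations are negligible. Set
$$
\sigma_{xy}=\varphi_>(x-y)-D_xD_yU,\qquad \sigma_{x_1x_2x_3}=-D_{x_1}D_{x_2}D_{x_3}U,\qquad Z=\tfrac12(U_2^0-U_2)+\tilde T-T .
$$
The variables $\sigma$ are uniformly bounded. Up to a function of $\mathcal N$, the state $\Psi$ equals $e^{T+Z}\prod_{i<j}f(x_i-x_j)$.

**Lemma 5.** *We have*
$$
\big\|\sigma_{xy}-2(X-\varrho)(h(x,y,\cdot))\big\|_{(2)}\lesssim\varrho^{10}\big(\varphi_>(x-y)+\mathbf 1_{|x-y|\le\xi}\big),
$$
$$
\|\sigma_{x_1x_2x_3}-2h(x_1,x_2,x_3)\|_{(2)}\lesssim\varrho^{10},\qquad \mathbb E\sum_i|\nabla_iZ|^2\lesssim\varrho^{20}|\Lambda| .
$$

**Proof.** A linear statistic $Y=(X-\varrho)(\chi)$ has mean zero. Lemma 4, applied to $Y^n$, gives
$$
\mathbb EY^{2n}\le(\mathbb EY^n)^2+C_n\varrho\|\chi\|_2^2\big(\mathbb EY^{2n-2}+\|\chi\|_\infty^{2n-2}\big).
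$$
By Young's inequality and induction over powers of two, $\|Y\|_{(n)}\le C_n(\sqrt\varrho\|\chi\|_2+\|\chi\|_\infty)$. In particular $\|Y_t(y)\|_{(n)}\le C_n\varrho\varepsilon^{1/2}$ for $t\ge t_0$. As $\tau$ is of order $\varrho\varepsilon^{1/3}$, the event $|Y_t(y)|>\tau/4$ has probability $O(\varrho^{100})$, uniformly in $t$ and $y$.

Off this event, $Y_t(y)$ stays in the region where $\Phi$ is quadratic, even after three points are added. Minkowski's inequality in $(t,y)$ and Hölder's inequality now give the claimed bounds for the contributions of $U_2-U_2^0$. For the gradient we use that $\mathbb E\sum_i|\nabla_iZ|^2=\mathbb E\int\lambda(x)|\nabla_xZ(X+x)|^2dx$.

Let $\Omega_x$ be the event that for some scale $s$ more than $n_s/4$ points lie within $8s$ of $x$. By (13), a set $B$ contains at least $n$ points with probability at most $(110\varrho|B|)^n/n!$. Therefore
$$
\mathbb P(\Omega_x)\le\sum_s\big(C_0\min(\delta,\varrho s^3)\big)^{n_s/4}\lesssim\varrho^{100}.
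$$
For $s\le\varrho^{-1/6}$ we used $n_s\ge\delta^{-1/2}$ with $\delta$ small. For larger $s$ we used $n_s\ge\varrho^{-1/12}$.

Off $\Omega_x$, we have $D_x\tilde T=D_xT$, also after two further points are added. On $\Omega_x$, the relevant differences and gradients of $\tilde T-T$ are bounded by a constant times $(\xi+X(\{|y-x|\le\xi\}))^3$. By (13), the $\|\cdot\|_{(4)}$ norm of this quantity is $O(\xi^3)$. Hölder's inequality completes the proof. $\square$

### Correlation functions

Put $\eta_x=\lambda(x)/\varrho-1$. This variable is bounded and has mean zero. Since $\lambda(x;X+y)=\lambda(x)f(x-y)^2e^{\sigma_{xy}}$, we have
$$
\varrho_2(x,y)=\varrho^2(f^2\gamma)(x-y),\qquad \gamma(x-y)=\mathbb E\big[(1+\eta_x)(1+\eta_y)e^{\sigma_{xy}}\big].
$$
We also define $G=f^2\gamma-1$ and $G_3=\varrho^{-3}\varrho_3-\varrho^{-2}\sum_{i<j}\varrho_2(x_i,x_j)+2$.

**Lemma 6.** *Uniformly on the torus,*
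$$
\gamma=1+K_0-32\pi\beta\varrho\operatorname{Lg}+O(\varrho\sqrt\ell).\tag{14}
$$
*For $1\le R\le\xi$,*
$$
G_3=2h+4P+O\big(\varepsilon r^{-1}+\sqrt\ell\,r^{-3/2}R^{-1}\big).\tag{15}
$$

**Proof.** *Step 1: moments.* We have $\int h(x,y,x')^2dx'\lesssim\langle x-y\rangle^{-1}$. Lemmas 4 and 5 therefore give $\|\sigma_{xy}\|_{(2)}\lesssim\bar\sigma(x-y)$, where
$$
\bar\sigma=\varepsilon\langle x\rangle^{-1/2}\mathbf 1_{|x|\le\xi}+\varrho^{10}\varphi_>,\qquad \|\bar\sigma\|_2\lesssim1,\qquad\bar\sigma\lesssim\langle x\rangle^{-1}.
$$
Next,
$$
D_y\eta_x=-m(x-y)+\zeta_{xy},\qquad \zeta_{xy}=-m(x-y)\eta_x+f(x-y)^2(1+\eta_x)(e^{\sigma_{xy}}-1).
$$
In particular $|D_y\eta_x|\lesssim m(x-y)+|\sigma_{xy}|$. Lemma 4, applied to $\eta_x$ and $\eta_x^2$, yields
$$
\mathbb E\eta_x^2\lesssim\varrho\int(m^2+\bar\sigma^2)\lesssim\varepsilon,\qquad 
\mathbb E\eta_x^4\lesssim\varepsilon^2+\varrho\int(\varepsilon m^2+m^4+\bar\sigma^2)\lesssim\varepsilon^2.\tag{16}
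$$
Thus $\|\zeta_{xy}\|_{(2)}\lesssim\bar\zeta(x-y)$, where $\bar\zeta=\sqrt\varepsilon\,m+\bar\sigma$ and $\|\bar\zeta\|_2\lesssim1$. The variable
$$
q_x=\eta_x+(X-\varrho)(m(x-\cdot))
$$
has mean zero and $D_yq_x=\zeta_{xy}$. By Lemma 4 again, $\|q_x\|_{(2)}\lesssim\varepsilon$.

*Step 2: integration by parts.* Let $M$ be the random signed measure $X-\lambda(y)\,dy$. Then $q=\eta+\varrho\,m*\eta+m*M$, so that $\eta=-\kappa*M+S*q$. By (11), for every $F$ as in Lemma 4,
$$
\mathbb E[\eta_xF]=-\varrho\int\kappa(x-y)\,\mathbb E[(1+\eta_y)D_yF]\,dy+O(\varepsilon\|F\|_{(2)}).\tag{17}
$$
By Lemma 2(ii), $\|\kappa\|_2^2\lesssim\xi$. Also $\varrho\|\kappa\|_1\le5$, because $\varrho\kappa+S$ is the Dirac measure. Another consequence of (11) is
$$
\mathbb E\big[\eta_0\,(X-\varrho)(\chi)\big]=\varrho\int\chi\,G.\tag{18}
$$

*Step 3: two points.* Write $\gamma=1+K+J$ with $K(x)=\mathbb E\eta_0\eta_x=O(\varepsilon)$. By (16) and Lemma 5,
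$$
J(x)=\mathbb E[(1+\eta_0)(1+\eta_x)(e^{\sigma_{0x}}-1)]=\mathbb E[(\eta_0+\eta_x)\sigma_{0x}]+O(\varrho).\tag{19}
$$
In particular $|J|\lesssim\sqrt\varepsilon\,\bar\sigma+\varrho$. Put $I=f^2J-mK$. Then $|I|\lesssim\sqrt\varepsilon\,\bar\zeta+\varrho$, so $\varrho\,|\kappa|*|I|\lesssim\varrho$. Moreover,
$$
G=-m+K+I,\qquad \mathbb E[(1+\eta_y)\zeta_{xy}]=I(x-y).
$$
Taking $F=q_x$ in (17) gives $\mathbb E\eta_0q_x=O(\varrho)$. On the other hand, (18) gives $\mathbb E\eta_0q_x=(K+\varrho\,m*G)(x)$. Hence
$$
K+\varrho\,m*K=\varrho\,m*m-\varrho\,m*I+O(\varrho).
$$
Convolving with $S$, we obtain $K=K_0+O(\varrho)$.

To evaluate $J$, combine (18), (19) and Lemma 5. By reflection symmetry the two terms in (19) contribute equally, so
$$
J(x)=4\varrho\int h(0,x,y)\,G(y)\,dy+O(\varrho).
$$
Here $G=-m+O(\varepsilon)$ and $|h(0,x,y)|\lesssim(\langle x\rangle+|y|)^{-2}\mathbf 1_{|y|\le\xi}$. By (9), replacing $G$ by $-2/\langle y\rangle$ changes the integral by $O(\sqrt\ell)$. For $C\langle x\rangle\le|y|\le\xi/C$ with $C$ large, (10) gives $h=\beta|y|^{-2}+O(|x||y|^{-3})$. The remaining $y$ contribute $O(1)$. Thus $J=-32\pi\beta\varrho\operatorname{Lg}+O(\varrho\sqrt\ell)$, which proves (14).

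*Step 4: three points.* Write $\eta_i=\eta_{x_i}$ and apply (17) with $x=x_1$ and $F=\eta_2\eta_3$. We have $\|F\|_{(2)}\lesssim\varepsilon$ and
$$
D_yF=\eta_2D_y\eta_3+\eta_3D_y\eta_2+D_y\eta_2\,D_y\eta_3 .
$$
Since $\mathbb E[(1+\eta_y)\eta_2]=O(\varepsilon)$, we get $|\mathbb E[(1+\eta_y)\eta_2D_y\eta_3]|\lesssim\sqrt\varepsilon\,\bar\zeta(x_3-y)$. The first two terms therefore contribute $O(\varrho)$ to (17).

For the third term put $m_i=(m+\bar\sigma)(x_i-y)$. Its absolute expectation is $O(m_2m_3)$, and $m_2m_3\lesssim(m_2+m_3)/r$. By Cauchy–Schwarz it contributes $O(\varepsilon/r)$. As $r\le\xi$, we conclude that $\mathbb E\eta_1\eta_2\eta_3=O(\varepsilon/r)$.

With subscripts $ij$ referring to the pair $x_i,x_j$, formula (13) reads
$$
\varrho^{-3}\varrho_3=\prod_{i<j}f_{ij}^2\ \mathbb E\Big[e^{\sigma_{x_1x_2x_3}}\prod_i(1+\eta_i)\prod_{i<j}e^{\sigma_{ij}}\Big].
$$
By Lemma 5 we may replace $\sigma_{x_1x_2x_3}$ by $2h$. Removing the factors $e^{\sigma_{ij}}$ costs $O(\sum\sqrt\varepsilon\,\bar\sigma_{ij}+\varrho)=O(\varepsilon/r)$. Since $e^{2h}\prod f_{ij}^2=1+O(1/r)$ and $K=O(\varepsilon)$, we find
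$$
\varrho^{-3}\varrho_3=e^{2h}\prod_{i<j}(1-m_{ij})+\sum_{i<j}K_{ij}+O(\varepsilon/r).
$$
Similarly $\varrho^{-2}\varrho_2(x_i,x_j)=1-m_{ij}+K_{ij}+O(\varepsilon/r)$. The terms $K_{ij}$ cancel in $G_3$. Two sides of the triangle are comparable to $R$, so
$$
G_3=2h+m_{12}m_{13}+m_{12}m_{23}+m_{13}m_{23}+O(\varepsilon r^{-1}+r^{-1}R^{-2}).
$$
Inserting (9) gives (15). $\square$

**Proof of Lemma 3.** Each component of $\Psi$ is in $H^1$, and the total energy is finite. Almost everywhere,
$$
|\nabla_i\Psi|^2=\frac12\nabla_i\Psi^2\cdot\Big(\sum_{j\ne i}\frac{\nabla f}{f}(x_i-x_j)+\nabla_iT\Big)+\Psi\nabla_i\Psi\cdot\nabla_iZ,
$$
where $\nabla f/f=0$ on $\{f=0\}$. Every term is integrable, because $\Psi$ contains the factor $f(x_i-x_j)$. By Lemma 5 and Cauchy–Schwarz, the last term contributes $O(\varrho^{10}(1+\mathcal E_L))$ per volume.

In the first term we integrate out all but two particles. Per volume this gives
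$$
\frac{\varrho^2}2\int\nabla(f^2\gamma)\cdot\frac{\nabla f}f=\varrho^2\int\Big(\gamma|\nabla f|^2+\frac14\nabla\gamma\cdot\nabla f^2\Big).
$$
By its definition $\gamma$ is bounded and in $H^1(\Lambda)$, and $\Delta f^2\in L^1$. We may therefore integrate by parts. Adding the potential energy, we obtain $\varrho^2\int\gamma W$.

The term with $T$ gives $-\frac12\mathbb E\sum_i\Delta_iT$. Since $\int\Delta h=0$, this equals $-\frac1{12}|\Lambda|\varrho^3\int G_3\Delta h$. Hence
$$
\mathcal E_L=\varrho^2\int\gamma W-\frac{\varrho^3}{12}\int G_3\,\Delta h+O\big(\varrho^{10}(1+\mathcal E_L)\big).
$$
Now insert Lemma 6. The error in (14) contributes $O(\varrho^3\sqrt\ell)$. So does the error in (15), because
$$
\int_1^\xi R^2\,dR\int_0^Rr^2\,dr\ \frac{1}{rR^3}\Big(\frac\varepsilon r+\frac{\sqrt\ell}{r^{3/2}R}\Big)\lesssim\sqrt\ell .
$$
In particular $\mathcal E_L\lesssim1$. Lemma 2(iii) allows us to let $L\to\infty$. $\square$

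## 5. The two- and three-particle scattering problems

From now on we work on $\mathbb R^3$. Put
$$
\psi=2u+\varphi_>,\qquad v=-\log(1-b)-\tfrac12\varphi_>,\qquad v_0=b-\tfrac12\varphi_>=w-\tfrac12\psi,
$$
so that $f=f_0e^v$.

**Proof of Lemma 2.** (i) Since $w=\int_0^\infty p_t*g\,dt$, we have
$$
b=\int_0^\infty\alpha(t)\,p_t*g\,dt,\qquad\alpha(t)=1-\frac{\omega(t)}{8\pi}\mathbf 1_{t<t_0}.
$$
The function $\alpha$ increases from $0$ to $1$, and $\alpha(t)\lesssim\varrho t$. Thus $0\le b\lesssim\varepsilon$ and $0\le u\le w\le\min(1,1/|x|)$. It follows that $f_1=1-u/(1-b)\in[0,1]$ and $\int(1-f_1^2)\le4\int u\le16\pi t_0$. The bound on $\varphi_>$ follows from $\omega\le8\pi$. Expanding (5) gives
$$
m=\psi-u^2+O(\varepsilon\psi).\tag{20}
$$
Since $|\hat\psi|\le\hat\varphi\lesssim\min(k^{-2},\xi/|k|)$, the squared $L^2$ norms of $\psi$, $u$ and $m$ are $O(\xi)$.

For $r\le\xi$, the definition of $\ell$ gives $g(\{|y|>r\})\le4\pi\min(1,\ell/r)$. Together with (2), this yields
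$$
u=\langle x\rangle^{-1}+O\big(\varepsilon+\sqrt\ell\,\langle x\rangle^{-3/2}\big),\tag{21}
$$
and (9) follows.

Next,
$$
-\Delta b=\int p_t*g\,d\alpha(t),\qquad-\Delta\varphi_>=\omega(t_0)p_{t_0}+\int_{t_0}^\infty\omega'p_t\,dt .
$$
Both functions have $L^1$ norm $O(1)$. Both are $O(\varrho/|x|)$, because $|\omega'|\lesssim\varrho$, $p_{t_0}\lesssim\varrho/|x|$ and $w\le1/|x|$. By Gauss's theorem, $|\nabla b|+|\nabla\varphi_>|\lesssim(\xi+|x|)^{-2}$. Hence
$$
|v|\lesssim\varepsilon,\quad|\nabla v|\lesssim(\xi+|x|)^{-2},\quad|\Delta v|\lesssim\frac\varrho{|x|},\quad\|\Delta v\|_1\lesssim1,\quad\|\nabla v-\nabla v_0\|_2\lesssim\varepsilon^{3/2}.\tag{22}
$$
The equation $\Delta f_0^2=2\nu$ and the product rule give
$$
|\nabla f|^2+\tfrac12Vf^2=\tfrac12\operatorname{div}(e^{2v}\nabla f_0^2)+f^2|\nabla v|^2,\tag{23}
$$
$$
W=\tfrac12\big(e^{2v}\nu-f^2\Delta v\big)=-\tfrac14\Delta m-\operatorname{div}(f^2\nabla v)+f^2|\nabla v|^2.\tag{24}
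$$
In particular $\|W\|_1\lesssim1$.

(ii) By (4),
$$
\frac1{1+\varrho\hat\varphi(k)}=1-16\varrho\int_0^1\sqrt{\frac s{1-s}}\ \frac{ds}{k^2+\mu^2+16\pi\varrho s}.
$$
The subtracted term is the Fourier transform of a positive function. Setting $k=0$ shows that its integral is less than $1$. So $1+\varrho\,\varphi*$ has an inverse of total variation at most $2$.

We have $\|\varphi_<\|_1\lesssim\xi^2$ and $\|\nabla\varphi_<\|_1\lesssim\xi$. Therefore $\|\varphi_<(\cdot-y)-\varphi_<\|_1\lesssim\xi\min(|y|,\xi)$, and $\|\psi-\varphi\|_1\lesssim\xi\ell$. With (20) we get
$$
\varrho\|\psi-\varphi\|_1+\varrho\|m-\varphi\|_1\lesssim\varepsilon\ell+\varepsilon^{2/3}.\tag{25}
$$
We may assume that the left side is at most $1/5$. A Neumann series then gives $S$.

(iii) The functions $1-f_1^2$, $\nabla f_1^2$, $\Delta f_1^2$ and $|\nabla f_1|^2$ are integrable, and $f_1\to1$ at infinity. Since $\mu>0$, the function $\varphi_>$ and its derivatives decay exponentially. Also $\int_{\mathbb R^3\setminus\Lambda}V\to0$. Hence the torus version of $W$ converges in $L^1$, and that of $m$ converges in $L^1\cap L^\infty$.

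This transfers (i) and (25), and so (ii), to large tori. By the resolvent identity, the torus version of $S$ differs from the periodization of $S$ by $o(1)$ in total variation. The convergence of $K_0$ follows by dominated convergence.

(iv) The function $Q-P$ is homogeneous of degree $-2$ and smooth where $r>0$. For $r_1\le y_1$, write the first term of $Q$ as
$$
\frac2{r_1y_1}-\frac4{\pi r_1y_1}\arctan\frac{\sqrt3\,r_1}{2y_1}.
$$
Then $Q-P$ is the sum of a smooth function and $r_1^{-1}(2/y_1-1/r_2-1/r_3)$. The last bracket is smooth and vanishes to second order at $x_2=x_3$. This gives the regularity and the bounds. At $x_2=x_3$,
$$
y_1^2(Q-P)=-\frac{2\sqrt3}\pi+2\cdot\frac43-1=\beta,
$$
which proves (10). $\square$

The next two lemmas evaluate the integrals that produce logarithms.

**Lemma 7.** *Up to errors $O(\sqrt\ell)$,*
$$
u*u^2=4\pi\operatorname{Lg},\qquad\int\operatorname{Lg}\,dg=4\pi\log\xi,\qquad\int\operatorname{Lg}\,W=2\pi\log\xi .
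$$

**Proof.** In $\int u(x-y)u(y)^2dy$, the region $|y|>\xi$ contributes $O(1)$, since $u\lesssim\langle x\rangle^{-1}$ and $\|u\|_2^2\lesssim\xi$. In the remaining region, (21) allows us to replace $u$ by $\langle\cdot\rangle^{-1}$ at a cost $O(\sqrt\ell)$. Finally,
$$
\int_{|y|\le\xi}\langle x-y\rangle^{-1}\langle y\rangle^{-2}dy=4\pi\operatorname{Lg}(x)+O(1).
$$

By (2), both $g$ and $\nu\,dx$ have mass $4\pi$. For $1\le r\le\xi$, both give mass $O(\min(1,\ell/r))$ to $\{|x|>r\}$. So the integral of $\operatorname{Lg}$ against either is $4\pi\log\xi+O(\sqrt\ell)$. The last claim now follows from the first form of $W$ in (24), because $\int\operatorname{Lg}|\Delta v|\lesssim1$ by (22). $\square$

**Lemma 8.** $E_3=(32\pi^2\beta+16\pi^2)\varrho^3\log\xi+O(\varrho^3)$.

**Proof.** In the variables $x=x_2-x_3$ and $y=x_1-\frac12(x_2+x_3)$, we have $\Delta=2\Delta_x+\frac32\Delta_y$. After rescaling to the standard Laplacian on $\mathbb R^3\times\mathbb R^3$, the first term of $Q$ is a multiple of $\arctan(|y|/|x|)/(|x||y|)$. This is harmonic, because the polar angle is harmonic in the plane. Hence, for $r>0$, we have $\Delta Q=0$ and
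$$
-\Delta(Q-P)=\Delta P=\sum_i\frac{r_j^2+r_k^2-r_i^2}{r_j^3r_k^3}.
$$
The integrand of $E_3$ is $O(r^{-2}R^{-4})$, so the two cutoff regions contribute $O(\varrho^3)$. By homogeneity,
$$
E_3=\frac{\varrho^3}6\log\xi\int_{1<R<e}(Q+P)\,\Delta P+O(\varrho^3),\tag{26}
$$
where $\Delta P$ denotes the pointwise Laplacian.

To compute $\int Q\Delta P$, remove the tubes $\{r_i<\alpha\}$ and apply Green's identity. The spheres $R=1$ and $R=e$ contribute nothing, since $P$ and $Q$ have the same degree of homogeneity. On the tube $|x|=\alpha$, with $\partial=\partial/\partial|x|$, Lemma 2(iv) gives
$$
Q\,\partial P-P\,\partial Q=(Q-P)\,\partial P-P\,\partial(Q-P)=-\frac{2\beta}{|y|^3\alpha^2}+O(\alpha^{-1}).
$$
As $\alpha\to0$, each of the three tubes contributes $16\pi\beta\int_{1<\sqrt2|y|<e}|y|^{-3}dy=64\pi^2\beta$. Thus $\int Q\Delta P=192\pi^2\beta$.

To compute $\int P\Delta P$, use the side lengths as coordinates. The measure is $8\pi^2r_1r_2r_3\,dr_1dr_2dr_3$, and $r_1r_2r_3P$ is the perimeter. By homogeneity, the integral is $8\pi^2$ times the integral of $\Delta P$ over triangles of perimeter one. These have sides $s,t,1-s-t$ with $s,t<\frac12<s+t$. We restrict all sides to be larger than $\alpha$ and use symmetry to get
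$$
\int P\Delta P=24\pi^2\lim_{\alpha\to0}\iint_{\substack{\alpha<s,t<1/2\\ s+t>1/2}}\frac{2s-1+2(1-s)t}{s^3t^3}\,dt\,ds .
$$
The restriction on the third side has been dropped, since this integrand is bounded where that side is small.

For $s<\frac12-\alpha$, the inner integral runs over $(\frac12-s,\frac12)$ and is exactly zero. For $s=\frac12-s'$ with $0<s'<\alpha$, it equals $8(\alpha^{-1}-s'\alpha^{-2})+O(1)$. The limit is therefore $4$, and $\int P\Delta P=96\pi^2$. Inserting both values in (26) proves the lemma. $\square$

## 6. The minimization

It remains to evaluate $E_2$. For $k\in\mathbb R^3$ put $q=\xi|k|$ and
$$
d_k=1-\frac{\hat g(k)}{4\pi},\qquad y_k^0=\frac{4\pi}{q^2},\qquad y_k=\varrho\hat w(k)=(1-d_k)y_k^0,\qquad x_k=\varrho\hat\psi(k)=\varrho\hat\varphi-d_k\varrho\hat\varphi_< .
$$
We have $0\le d_k\le2$ and $|x_k|\lesssim\min(q^{-1},q^{-2})$. By (25), both $x_k$ and $\varrho\hat m(k)$ are at least $-1/4$. For $q\ge1$, the bound $\alpha(t)\lesssim\varrho t$ gives
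$$
\varrho\hat\varphi_<=2y_k^0+O(q^{-4}),\qquad\varrho\hat u=y_k+O(q^{-4}),\qquad x_k=2y_k+O(q^{-4}).\tag{27}
$$
Let $\Gamma(x)=x^2/(1+x)$ and define
$$
E_B=\int k^2\Big[\Big(y_k-\frac{x_k}2\Big)^2+\Big(y_k-\frac{x_k}4\Big)\Gamma(x_k)\Big]\frac{dk}{(2\pi)^3}.
$$

**Lemma 9.** $E_2=4\pi\varrho^2+E_B-(48\pi^2+64\pi^2\beta)\varrho^3\log\xi+O(\varrho^3\sqrt\ell)$.

**Proof.** We have $\varrho\hat K_0=\Gamma(\varrho\hat m)$. Define $K_1$ by $\varrho\hat K_1=\Gamma(x_k)$. Since $\Gamma(x_k)\lesssim\min(q^{-1},q^{-4})$,
$$
\|K_1\|_\infty\lesssim\varepsilon,\qquad\|\nabla K_1\|_2^2\lesssim\varepsilon,\qquad\|\Delta K_1\|_2^2\lesssim\varepsilon^3.\tag{28}
$$
On $[-\frac14,\infty)$ we have $|\Gamma''|\lesssim1$, $|\Gamma'(x)|\lesssim|x|$ and $|\Gamma'(x)-2x|\lesssim\min(|x|,x^2)$. By (20), $\|m-\psi\|_2\lesssim1$ and $\|m-\psi+u^2\|_2\lesssim\sqrt\varepsilon$. Also $\|\widehat{u^2}\|_\infty\lesssim\xi$. Taylor's formula thus gives
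$$
\big\|\hat K_0-\hat K_1+2x_k\widehat{u^2}\big\|_1\lesssim\varrho+\varrho\|\psi\|_2\sqrt\varepsilon+\xi^{-3}\xi\lesssim\varrho .
$$
As $\varphi_>*u^2\lesssim1$, it follows that $K_0=K_1-4\varrho\,u*u^2+O(\varrho)$. By Lemma 7,
$$
E_2=\varrho^2\int(1+K_1)W-2\pi(16\pi+32\pi\beta)\varrho^3\log\xi+O(\varrho^3\sqrt\ell).\tag{29}
$$

From (22) and (23),
$$
\int W=4\pi+\int f^2|\nabla v|^2=4\pi+\int|\nabla v_0|^2+O(\varrho).
$$
Next use the second form of $W$ in (24), together with (20), (22), (28) and $\|m\nabla v\|_2\lesssim\varepsilon^{3/2}$. This gives
$$
\int K_1W=\int\nabla v_0\cdot\nabla K_1-\frac14\int(\psi-u^2)\,\Delta K_1+O(\varrho).
$$
Since $\varrho\hat v_0=y_k-x_k/2$, Plancherel's theorem yields
$$
\varrho^2\int(1+K_1)W=4\pi\varrho^2+E_B+\frac{\varrho^2}4\int u^2\Delta K_1+O(\varrho^3).
$$
By (27) and $\hat g=q^2y_k$, we have $|k^2\hat K_1-4\varrho\,\hat g\hat u|\lesssim\min(1,q^{-4})$. Hence $-\Delta K_1=4\varrho\,g*u+O(\varepsilon^3)$, and Lemma 7 gives
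$$
\frac14\int u^2\Delta K_1=-\varrho\int(u*u^2)\,dg+O(\varrho)=-16\pi^2\varrho\log\xi+O(\varrho\sqrt\ell).
$$
Together with (29), this proves the lemma. $\square$

The choice (4) almost minimizes the integrand of $E_B$, as the proof of the next lemma shows.

**Lemma 10.** *There is an absolute constant $c_1>0$ such that*
$$
E_B\le4\pi\varrho^2\frac{128}{15\sqrt\pi}\sqrt\varrho-c_1\varrho^3\ell+O\big(\varrho^3(1+\varepsilon\ell^2)\big).
$$

**Proof.** Since $g$ is radial,
$$
d_k=\frac1{4\pi}\int\Big(1-\frac{\sin(|k||x|)}{|k||x|}\Big)dg(x)\le2\varepsilon\ell(1+q).\tag{30}
$$
So either $d_k\le\frac12$, or $q$ is so large that $|y_k|\le y_k^0\le\frac18$. In both cases $1+4y_k\ge\frac12$. The bracket in $E_B$ equals
$$
j(y_k)+\frac{\big(1+x_k-\sqrt{1+4y_k}\big)^2}{4(1+x_k)},\qquad j(y)=y^2-y-\frac12+\frac12\sqrt{1+4y}.\tag{31}
$$

To bound the second term, write $1+x_k-\sqrt{1+4y_k}=A_k+B_k$, where
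$$
A_k=1+\varrho\hat\varphi-\sqrt{1+4y_k^0},\qquad B_k=d_k\Big(\frac{4y_k^0}{\sqrt{1+4y_k^0}+\sqrt{1+4y_k}}-\varrho\hat\varphi_<\Big).
$$
By (4), $|A_k|\lesssim\min(q^{-1},\varepsilon^{2/3}q^{-3})$. By (27) and (30), $|B_k|\lesssim\varepsilon\ell\min(q^{-1},q^{-3})$. The second term of (31) therefore contributes at most a constant times
$$
\xi^{-5}\int_0^\infty q^4(A_k^2+B_k^2)\,dq\lesssim\xi^{-5}(\varepsilon+\varepsilon^2\ell^2)=\varrho^3(1+\varepsilon\ell^2).
$$

With $y_k^0$ in place of $y_k$, the first term gives the Lee–Huang–Yang integral [LHY]:
$$
\int k^2j(y_k^0)\frac{dk}{(2\pi)^3}=\frac12\int\Big(\sqrt{k^4+16\pi\varrho k^2}-k^2-8\pi\varrho+\frac{(8\pi\varrho)^2}{2k^2}\Big)\frac{dk}{(2\pi)^3}=4\pi\varrho^2\frac{128}{15\sqrt\pi}\sqrt\varrho .
$$
The derivative $j'(y)=2y-1+(1+4y)^{-1/2}$ is nonnegative for $y>-\frac14$, and $j'(y)\gtrsim y^2$ on $[0,4\pi]$. Hence $j(y_k)\le j(y_k^0)$ for all $k$, and $j(y_k^0)-j(y_k)\gtrsim d_kq^{-6}$ for $q\ge1$. It follows that
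$$
\int k^2\big(j(y_k^0)-j(y_k)\big)dk\gtrsim\varrho^3\int_{1/\xi}^\infty\frac{d_k}{|k|^2}\,d|k|\gtrsim\varrho^3(\ell-1).
$$
In the last step we inserted (30) and kept only $|k|\ge1/\min(|x|,\xi)$, where its integrand is at least $1-\sin1$. $\square$

**Proof of Theorem 1.** By Lemmas 8 and 9, the total coefficient of $\varrho^3\log\xi$ in $E_2+E_3$ is
$$
32\pi^2\beta+16\pi^2-48\pi^2-64\pi^2\beta=-32\pi^2(1+\beta)=-64\pi\Big(\frac{4\pi}3-\sqrt3\Big).
$$
By Lemmas 3 and 10, the remaining corrections to the Lee–Huang–Yang energy are at most
$$
\varrho^3\big[O(\sqrt\ell+\varepsilon\ell^2)-c_1\ell\big]\le\varrho^3\big(C-\tfrac12c_1\ell\big),
$$
provided $\varepsilon\ell$ is small. Since $\log\xi=-\frac12\log\varrho$, we obtain
$$
\limsup_{L\to\infty}\mathcal E_L\le4\pi\varrho^2\Big[1+\frac{128}{15\sqrt\pi}\sqrt\varrho+8\Big(\frac{4\pi}3-\sqrt3\Big)\varrho\log\varrho+(C-c\ell)\varrho\Big].\tag{32}
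$$

Finally we pass to a fixed particle number. Let $N/L^3\to\varrho$, and take the trial state at a slightly larger density $\varrho'$. Its number variance is $O(L^3)$, so $\mathbb P(\mathcal N\ge N)\to1$. Since $V\ge0$, the energy $E(n,L)$ is nonnegative and nondecreasing in $n$. Therefore
$$
E(N,L)\,\mathbb P(\mathcal N\ge N)\le L^3\mathcal E_L .
$$
Thus $\varrho\,e(\varrho)$ is bounded by the right side of (32) at density $\varrho'$. This bound and the ratio $\ell/\xi$ are continuous in the density. Letting $\varrho'\downarrow\varrho$ and restoring $a$ proves (8). $\square$
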